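\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tL}{\widetilde{L}}
\newcommand{\tE}{\widetilde{E}}
\DeclareMathOperator{\sign}{sign}

\title{Hyperbolic Poincar\'e duality groups over finite fields\\
with no homology manifold model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For each prime $p$ we construct a torsion-free hyperbolic group that satisfies
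Poincar\'e duality over $\F_p$ but is not the fundamental group of any closed
aspherical $\F_p$-homology manifold. This answers a question of Davis over every
ring of positive characteristic, with groups that have finite classifying spaces.
The signature of these groups is not multiplicative under passage to subgroups
of finite index.
\end{abstract}

\section{Introduction}

Let $R$ be a non-zero commutative ring and let $G$ be a group with a finite
$K(G,1)$. Then $G$ is an \emph{$n$-dimensional Poincar\'e duality group over $R$} if
\[
H^i(G,RG)=0 \ \text{ for } i\ne n \qquad\text{and}\qquad H^n(G,RG)\cong R\ .
\]
The basic examples are the fundamental groups of closed aspherical $R$-homology
manifolds. Extending a problem of Wall, Davis asked whether every torsion-free,
finitely presented Poincar\'e duality group over $R$ arises in this way
\cite[Question~3.5]{Da00}. (See \cite{WW24} for a recent account.)
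Here we show that the answer is no whenever $R$ has positive characteristic,
even if $G$ is required to be hyperbolic.

\begin{defn}
An \emph{$R$-homology $n$-manifold} is a finite-dimensional, locally compact,
metrizable ANR $M$ such that $H_*(M,M-x;R)\cong H_*(\R^n,\R^n-0;R)$ for all
$x\in M$. It is \emph{closed} if it is compact, and \emph{polyhedral} if it is a
simplicial complex. If $Y$ is a finite complex and $[Y]$ is a basis of
$H_4(Y;\Q)\cong\Q$, then $\sign(Y)$ is the signature of the form
$\langle a\cup b,[Y]\rangle$ on $H^2(Y;\Q)$. The signature of a group is that of
its classifying space.
\end{defn}

\begin{main}
Let $m\ge 2$ be an integer and set $\lambda=1+m(t-2+t^{-1})$. There is a
torsion-free hyperbolic group $G=G_m$, with a finite $4$-dimensional classifying
space, such that for every commutative ring $R$
\[
H^i(G,RG)\cong
\begin{cases}
R & i=4,\\[2pt]
\displaystyle\bigoplus_{j=1}^\infty R[t,t^{-1}]/(\lambda) & i=3,\\[2pt]
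0 & \text{otherwise}
\end{cases}
\]
as $R$-modules. If $p$ is a prime dividing $m$, then $G$ is a $4$-dimensional
Poincar\'e duality group over $\F_p$, and
\begin{enumerate}
\item no subgroup of finite index in $G$ is the fundamental group of a closed
aspherical $\F_p$-homology manifold;
\item $G$ has signature zero, but has a subgroup of index two with non-zero
signature;
\item $G$ has no free, simplicial, cocompact action on an orientable,
$\F_p$-acyclic, polyhedral $\F_p$-homology manifold.
\end{enumerate}
\end{main}

\begin{exmp}
Take $m=2$, so that $\lambda=2t-3+2t^{-1}$ is the Alexander polynomial of the
knot $5_2$. Modulo $2$ this polynomial is $1$, and the cohomology of $G$ with
$\F_2G$ coefficients is that of an aspherical $4$-manifold group. Over $\Q$ it is
not a unit, so $H^3(G,\Q G)$ is infinite dimensional; this is the source of (1).
The change of sign between $\lambda(1)=1$ and $\lambda(-1)=-7$ is the source of
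(2) and (3).
\end{exmp}

Fowler answered Davis's question negatively for $R=\Q$ \cite{Fo12}. His group is
excluded by a finiteness property: it has no finite classifying space. As far as
we know, no counterexample that does have a finite classifying space was known
over any ring. For $R=\Z$ and $n\ge 6$, Bartels, L\"uck and Weinberger showed that
the answer is yes for groups satisfying the Farrell--Jones conjectures, in
particular for hyperbolic groups \cite{BLW10}. The recent preprint \cite{OAI26}
gives a $4$-dimensional integral Poincar\'e duality group, with a finite
classifying space, that is not the fundamental group of a closed aspherical
topological $4$-manifold; that statement concerns manifolds rather than homology
manifolds. Groups that satisfy duality over $\Q$ but not over $\Z$ appear in
\cite{DL98}. Wall constructed Poincar\'e complexes whose signature is not
multiplicative \cite{Wa67}, but they have finite fundamental groups.

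Our approach shares a splitting formula with Jensen and Meier's computation of the cohomology of a
right angled Artin group with group ring coefficients \cite{JM05}. They view the
universal cover as a union of chambers for a right angled reflection group, split
its cohomology into one summand for each element of that group following Davis
\cite{Da98}, and then use excision to read off the summands from links. In their
setting every summand is the cohomology of a finite complex, so summands that
vanish over $\F_p$ also vanish over $\Q$. We use the same splitting for an
infinite nerve on which $\Z$ acts. The links are spheres, which produces the
single class in degree four, and the remaining summands are copies of an Alexander
module, which can vanish over $\F_p$ alone. The groups themselves are obtained
from Davis's reflection group trick \cite{Da83}. That this trick carries the
relative cohomology of a chamber into the cohomology with group ring coefficients
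is known from \cite{Da98} and \cite{DDJO06}.

At the end of the last section we deduce counterexamples over every ring of
positive characteristic and in every dimension $n\ge4$. Our method does not
address $R=\Z$, and for $n>4$ our examples are not hyperbolic.

\section{Background and Definitions}

If a group $G$ acts freely and cocompactly on a contractible complex $\U$, then
\[
H^*(G,RG)\cong H^*_c(\U;R)
\]
(see \cite[VIII.7]{Br82}). In particular these $R$-modules do not change on
passing to a subgroup of finite index. We will build $\U$ out of copies of the
following chamber. From now on $m$ and $\lambda$ are as in the Main Theorem.

\begin{defn}\label{defn:chamber}
Write $t$ for a generator of $\pi_1(S^1\times D^3)$. Start with a small unknot in
$S^1\times S^2$, and perform $m$ positive crossing changes, in each of which a
finger travels once around the $S^1$ factor. The resulting knot bounds an immersed
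disk in $S^1\times D^3$ with $m$ positive double points, each having group element
$t^{\pm1}$. Attach a $2$-handle along this knot, choosing the framing so that the
sphere $\Sigma$ formed by the disk and the core of the handle has normal Euler
number $1-2m$. Call the resulting compact oriented $4$-manifold $E$. (This is the
standard realization of a Hermitian form; compare \cite{Le65} and
\cite[Theorem~5.8]{Wa70}.)

Then $E\simeq S^1\vee S^2$, the class of $\Sigma$ freely generates $H_2(\tE)$ over
$\Z[t,t^{-1}]$, and in the universal cover $\tE$ one has
\begin{equation}\label{eq:form}
\sum_{k\in\Z}(\Sigma\cdot t^k\Sigma)\,t^k=(1-2m)+m(t+t^{-1})=\lambda\ .
\end{equation}
Let $L=\partial E$, and let $X$ be the result of attaching a $3$-cell to $E$ along
$\Sigma$. Thus $X\simeq S^1$. We denote the preimage of $L$ in the universal cover
$\tX$ by $\tL$. Since $E$ is built from $L\times[0,1]$ with handles of index at
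least two, $\pi_1(L)\to\pi_1(E)$ is onto. Hence $\tL$ is a connected, oriented
$3$-manifold.
\end{defn}

A flag complex is \emph{flag-no-square} if each cycle of length four has a diagonal.

\begin{thm}[Przytycki--\'Swi\k{a}tkowski \cite{PS09}]
Every finite simplicial complex of dimension three has a flag-no-square subdivision.
\end{thm}

Fix a flag-no-square PL triangulation of $L$, with vertex set $V$. Give $X$ a
finite CW structure in which $E$ and the barycentric subdivision of $L$ are
subcomplexes, and in which $X-E$ is a single open cell. The lifted triangulation of
$\tL$ is a locally finite flag complex. Let $S$ be its vertex set. We identify each
simplex with its set of vertices, and we allow the empty simplex.

\begin{defn}
Let $W$ be the right angled Coxeter group
\[
W=\langle S \mid s^2=1 \text{ for all } s,\ \ ss'=s's \text{ if }\{s,s'\}
\text{ is an edge of }\tL\rangle\ ,
\]
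with word length $\ell$, and write $W_T$ for the subgroup generated by
$T\subset S$. The \emph{mirror} $\tX_s$ is the closed star of $s$ in the
barycentric subdivision of $\tL$. For $x\in\tX$ the set
$S(x)=\{s\mid x\in\tX_s\}$ is a simplex. Define
\[
\U=(W\times\tX)/\!\sim\ ,
\]
where $(w,x)\sim(w',x)$ if $w^{-1}w'\in W_{S(x)}$.

The deck transformation $t$ permutes $S$, and $\Gamma=W\rtimes\langle t\rangle$
acts on $\U$. Let $W_0=(\Z/2)^V$, and let $G$ be the kernel of the homomorphism
$\Gamma\to W_0$ that kills $t$ and sends each $s\in S$ to its image in $V$. Finally
let $Y$ and $P$ be the complexes formed in the same way as $\U$, but from
$W_0\times X$ and $W_0\times E$, using the stars of the vertices of $L$ as mirrors.
\end{defn}

\begin{thm}[Davis; see \cite{Da83} and {\cite[\S11.1]{Da08}}]\label{thm:trick}
The complex $\U$ is contractible, $G$ acts freely on it, and $\U/G=Y$. The complex
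$P$ is a closed PL $4$-manifold. It is oriented by giving the chamber $uE$ the
orientation of $E$ when $u\in W_0$ has even length, and the opposite orientation
when $u$ has odd length.
\end{thm}

So $Y$ is a finite $4$-dimensional $K(G,1)$, and $G$ is torsion-free. Note that $Y$
is obtained from $P$ by attaching one $3$-cell in each chamber.

For a simplex $\sigma$ of $\tL$ put
\[
\tL_\sigma=\bigcup_{s\in S-\sigma}\tX_s\ ,
\]
so that $\tL_\emptyset=\tL$. For $w\in W$ the set
$\sigma(w)=\{s\mid \ell(ws)<\ell(w)\}$ is a simplex, and it is empty only for $w=1$.
The next lemma is Davis's formula \cite{Da98}. Because $S$ is infinite and the
chamber is not compact we include a proof, which follows \cite{DDJO06}.

\begin{lem}\label{lem:sum}
For every commutative ring $R$,
\[
H^*(G,RG)\cong\bigoplus_{w\in W}H^*_c\bigl(\tX,\tL_{\sigma(w)};R\bigr)\ .
\]
\end{lem}

\begin{proof}
The set $S(x)$ is constant on each open cell $c$ of $\tX$; call it $S(c)$. For a
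simplex $T$ let $F_T$ be the module of finitely supported functions $W\to R$ that
are constant on each coset $wW_T$. The cells of $\U$ over $c$ correspond to the
cosets of the finite group $W_{S(c)}$, so
\[
C^*_c(\U;R)=\bigoplus_c F_{S(c)}\ .
\]
If $c$ meets the closure of $c'$ then $S(c')\subset S(c)$. The corresponding
component of the coboundary is the inclusion $F_{S(c)}\subset F_{S(c')}$,
multiplied by the incidence number of $c$ and $c'$.

Each coset of $W_T$ has a unique longest element, and $w$ is the longest element of
$wW_T$ exactly when $T\subset\sigma(w)$. Let $b_w$ be the characteristic function
of $wW_{\sigma(w)}$. If $T\subset\sigma(w)$, then $b_w$ is the characteristic
function of $wW_T$ plus those of finitely many cosets of $W_T$ whose elements are
all shorter than $w$. By induction on length, $\{b_w\mid T\subset\sigma(w)\}$ is a
basis of $F_T$.

These bases are compatible with the inclusions among the $F_T$. Therefore
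$C^*_c(\U;R)$ is a direct sum of subcomplexes indexed by $W$, where the subcomplex
for $w$ has one generator for each cell $c$ with $S(c)\subset\sigma(w)$. These are
the cells that do not lie in $\tL_{\sigma(w)}$, and the subcomplex is
$C^*_c(\tX,\tL_{\sigma(w)};R)$.
\end{proof}

\begin{lem}\label{lem:hyperbolic}
The group $G$ is hyperbolic.
\end{lem}

\begin{proof}
As $G$ has finite index in $\Gamma$, it is enough to consider $\Gamma$. Let
$\mathcal C$ be the graph with vertex set $W$ and an edge $\{w,ws\}$, labeled $s$,
for each $w\in W$ and $s\in S$. The group $\Gamma$ acts on $\mathcal C$ with
finitely many orbits of edges. The vertex stabilizers are the conjugates of
$\langle t\rangle$. Since $\langle t\rangle$ acts freely on $S$, the edge
stabilizers have order two.

The graph $\mathcal C$ is the $1$-skeleton of the Davis complex of $W$, a simply
connected cube complex whose vertex links are copies of $\tL$. Make each cube a
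regular hyperbolic cube with edge length $\epsilon$. Because $L$ is finite and
flag-no-square, for small $\epsilon$ the corresponding piecewise spherical metric
on $L$ is CAT(1) (\cite{Mo88}; see \cite[Appendix~I]{Da08}). Hence so is the metric
on its cover $\tL$. There are only finitely many shapes of cells, so the Davis
complex is CAT($-1$) and is quasi-isometric to its $1$-skeleton
\cite[I.7 and II.5]{BH99}. Thus $\mathcal C$ is a hyperbolic graph.

Next we check that $\mathcal C$ is \emph{fine}, meaning that each edge lies in only
finitely many embedded circuits of any given length $n$. Let $T$ be the set of
labels on such a circuit. Suppose $T$ were the disjoint union of non-empty sets
$T_1$ and $T_2$ with no edge of $\tL$ between them. Then $W_T=W_{T_1}*W_{T_2}$. An
embedded circuit in the Cayley graph of a free product stays in a coset of one
factor, which is a contradiction. So $T$ spans a connected subgraph of $\tL$, with
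at most $n$ vertices, that contains the label of the given edge. Since $\tL$ is
locally finite, there are finitely many possibilities for $T$, and hence for the
circuit.

It follows that $\Gamma$ is hyperbolic relative to $\langle t\rangle$ in the sense
of \cite[Definition~2]{Bo12}. A group that is hyperbolic relative to a hyperbolic
subgroup is hyperbolic \cite[Corollary~2.41]{Os06}.
\end{proof}

We also need two classical facts about homology manifolds. The first is
sheaf-theoretic Poincar\'e duality, together with Bredon's theorem on local
orientability.

\begin{thm}[{\cite[Chapter~V]{Bre97} and \cite{Bre69}}]\label{thm:duality}
Let $N$ be a finite-dimensional, locally compact, metrizable ANR and let $C$ be an
abelian group. Suppose that $H_i(N,N-x;C)=0$ for all $x\in N$ and all $i\neq n$,
and let $\OO$ be the local homology sheaf, whose stalks are the groups
$H_n(N,N-x;C)$. Then for compact $A\subset N$ there are isomorphisms
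\[
H_i(N,N-A;C)\cong H^{n-i}(A;\OO)\ ,
\]
natural in $A$. If $C=\F_p$ and $N$ is an $\F_p$-homology $n$-manifold, then $\OO$
is locally constant.
\end{thm}

\begin{lem}\label{lem:mult}
If $M$ is a closed, oriented, polyhedral $\Q$-homology $4$-manifold and $M'\to M$
is a double cover, then $\sign(M')=2\sign(M)$.
\end{lem}

\begin{proof}
Such an $M$ is a Witt space. Oriented Witt bordism is a generalized homology
theory, and the signature is an invariant of it \cite{Si83}. So taking the
signature of the induced double cover defines a homomorphism
$\Omega_4^{\rm Witt}(B\Z/2)\to\Z$. The space $B\Z/2$ is rationally acyclic, so the
classes given by $M'\to M$ and by the trivial double cover of $M$ differ by a
torsion element. The homomorphism therefore takes the same value on both.
\end{proof}

\section{Proof of the Main Theorem}

Our first task is to identify the summands in Lemma~\ref{lem:sum}.

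\begin{lem}\label{lem:summands}
Let $\sigma$ be a simplex of $\tL$. Then
\[
H^i_c(\tX,\tL_\sigma;R)\cong
\begin{cases}
R & i=4 \text{ and } \sigma=\emptyset,\\
R[t,t^{-1}]/(\lambda) & i=3,\\
0 & \text{otherwise.}
\end{cases}
\]
\end{lem}

\begin{proof}
All coefficients are in $R$, and we write $\Lambda=R[t,t^{-1}]$. Suppose first that
$\sigma=\emptyset$. By Lefschetz duality $H^i_c(\tE,\tL)\cong H_{4-i}(\tE)$. This is
$R$ for $i=4$, is $\Lambda$ for $i=2$, and is zero otherwise. The complex $\tX$ is
obtained from $\tE$ by attaching a $3$-cell along each sphere $t^k\Sigma$, so
$H^*_c(\tX,\tE)$ is a copy of $\Lambda$ in degree three. The sequence of the triple
$(\tX,\tE,\tL)$ shows that $H^i_c(\tX,\tL)$ is $R$ for $i=4$, is zero for
$i\neq2,3,4$, and fits into an exact sequence
\[
0\to H^2_c(\tX,\tL)\to\Lambda\xrightarrow{\ \delta\ }\Lambda\to H^3_c(\tX,\tL)\to0\ .
\]
The map $\delta$ evaluates the dual of $t^j\Sigma$ on each of the spheres
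$t^k\Sigma$. By (\ref{eq:form}) it is multiplication by $\pm\lambda$. The
coefficients $m$ and $1-2m$ of $\lambda$ generate the unit ideal, so $\lambda$ is
not a zero divisor in $\Lambda$. This proves the lemma for the empty simplex.

Now let $\sigma\ne\emptyset$. The union $B$ of the mirrors $\tX_s$ with $s\in\sigma$
is a regular neighborhood of a simplex in a PL $3$-manifold, hence a ball, and
$\tL_\sigma$ is the complement of its interior in $\tL$. By excision
$H^*(\tL,\tL_\sigma)\cong H^*(B,\partial B)$ is a copy of $R$ in degree three. The
connecting homomorphism of the triple $(\tX,\tL,\tL_\sigma)$ is the composite
\[
H^3(\tL,\tL_\sigma)\to H^3_c(\tL)\to H^4_c(\tX,\tL)\ .
\]
The first map is an isomorphism because $\tL$ is a connected oriented
$3$-manifold. The second is an isomorphism because $X\simeq S^1$, so that
$H^*_c(\tX)$ is concentrated in degree one. Hence $H^4_c(\tX,\tL_\sigma)=0$, and
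$H^i_c(\tX,\tL_\sigma)\cong H^i_c(\tX,\tL)$ for all $i\ne4$.
\end{proof}

The next lemma is the obstruction to an aspherical model. The reason it holds is
that in a homology manifold, duality modulo $p^k$ is uniform in $k$.

\begin{lem}\label{lem:anr}
Let $H$ be a group with a finite classifying space. If $H$ is the fundamental group
of a closed aspherical $\F_p$-homology $n$-manifold $M$, then $H^i(H,\Q H)=0$ for
all $i\ne n$.
\end{lem}

\begin{proof}
Let $N$ be the universal cover of $M$; it is contractible. By induction on $k$,
using the coefficient sequences $0\to\Z/p\to\Z/p^{k+1}\to\Z/p^k\to0$, the local
homology of $N$ with coefficients in $\Z/p^k$ is concentrated in degree $n$, and
the local homology sheaves $\OO_k$ form exact sequences
\[
0\to\OO_1\to\OO_{k+1}\to\OO_k\to0\ .
\]
We claim that each $\OO_k$ is constant. The sheaf $\OO_1$ is locally constant by
Theorem~\ref{thm:duality}, and so it is constant. Thus $H^1(N;\OO_1)=0$, and the
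displayed sequence remains exact on global sections. If $\OO_k$ is constant, the
five lemma shows that the global sections of $\OO_{k+1}$ map isomorphically to each
stalk. This proves the claim.

Fix $i\ne n$. Each compact $A\subset N$ contracts to a point inside some compact
$A'\supset A$. The restriction $H^{n-i}(A')\to H^{n-i}(A)$ is then zero for all
constant coefficients. By Theorem~\ref{thm:duality},
\begin{equation}\label{eq:uniform}
H_i(N,N-A';\Z/p^k)\to H_i(N,N-A;\Z/p^k)\ \text{ is zero for every } k\ .
\end{equation}

Let $J$ be the universal cover of a finite $K(H,1)$. A homotopy equivalence between
$J/H$ and $M$ lifts to a proper homotopy equivalence between $J$ and $N$.
Consequently, given a compact set $D\subset J$, there are a compact set
$D'\supset D$ and sets $A\subset A'$ as above such that the inclusion
$(J,J-D')\to(J,J-D)$ factors, up to homotopy, through $(N,N-A')\to(N,N-A)$. Call a
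subcomplex of $J$ \emph{cofinite} if it contains all but finitely many cells. It
follows from (\ref{eq:uniform}) that each cofinite $J_1$ contains a cofinite $J_2$
for which
\[
H_i(J,J_2;\Z/p^k)\to H_i(J,J_1;\Z/p^k)\ \text{ is zero for every } k\ .
\]
The natural map $H_i(\,\cdot\,;\Z)\otimes\Z/p^k\to H_i(\,\cdot\,;\Z/p^k)$ is
injective. So the image of $H_i(J,J_2;\Z)$ lies in $\bigcap_k p^kH_i(J,J_1;\Z)$,
which is finite because $H_i(J,J_1;\Z)$ is finitely generated. Therefore
$H^i(J,J_1;\Q)\to H^i(J,J_2;\Q)$ is zero. Passing to the direct limit gives
$H^i(H,\Q H)=H^i_c(J;\Q)=0$.
\end{proof}

To compute signatures we use a double cover that treats the two orientations of
chambers differently.

\begin{lem}\label{lem:cover}
There is a double cover $Y'\to Y$ whose restriction to the chamber $uX$ is
connected if $u\in W_0$ has even length, and is trivial if $u$ has odd length.
\end{lem}

\begin{proof}
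Consider the dihedral group $(\langle a\rangle\times\langle b\rangle)\rtimes
\langle\tau\rangle$ of order eight, where $a$, $b$ and $\tau$ are involutions and
$\tau a\tau=b$. The element $z=ab$ is central. Choose a function
$\kappa\colon S\to\Z$ that increases by one under the deck transformation $t$, and set
\[
\varphi(t)=a\ ,\qquad \varphi(s)=\tau z^{\kappa(s)}\quad(s\in S)\ .
\]
The elements $\varphi(s)$ are commuting involutions, and
$a\,\tau z^{j}\,a^{-1}=\tau z^{j+1}$. So $\varphi$ extends to a homomorphism on
$\Gamma$.

Every element of $G$ has the form $wt^j$ with $\ell(w)$ even, and hence
$\varphi(G)\subset\langle a,b\rangle$. Let $\alpha\colon G\to\Z/2$ record the
exponent of $a$, and let $Y'$ be the corresponding cover. If $w\in W$ maps to
$u\in W_0$, then $\ell(w)$ has the same parity as the length of $u$, and the
fundamental group of $uX$ is generated, up to conjugacy in $G$, by $wtw^{-1}$.
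Finally, $\varphi(wtw^{-1})$ is $a$ when $\ell(w)$ is even and is $b$ when
$\ell(w)$ is odd.
\end{proof}

Let $P'$ be the preimage of $P$ in $Y'$. It is a closed, connected, oriented
$4$-manifold. Since $Y$ and $Y'$ are obtained from $P$ and $P'$ by attaching
$3$-cells, the fundamental classes of $P$ and $P'$ give bases of $H_4(Y;\Q)$ and
$H_4(Y';\Q)$.

\begin{lem}\label{lem:signature}
With these orientations, $\sign(Y)=0$ and $\sign(Y')=2^{|V|}$.
\end{lem}

\begin{proof}
All coefficients are rational. A generator of $W_0$ acts on $P$ by an orientation
reversing homeomorphism, so $\sign(P)=0$. By Lemma~\ref{lem:mult}, $\sign(P')=0$
as well.

By (\ref{eq:form}) the intersection form of $E$ is $(1)$, and that of its connected
double cover is
\[
\begin{pmatrix}1-2m&2m\\ 2m&1-2m\end{pmatrix}.
\]
This matrix has eigenvalues $1$ and $1-4m<0$, so it is non-degenerate and has
signature zero.

Let $K\subset H_2(P')$ be the span of the spheres along which the $3$-cells of
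$Y'-P'$ are attached. The components of the preimages of the chambers of $P$ have
disjoint interiors, and the attaching spheres in each component form a basis for
its second homology. Thus $K$ is the orthogonal direct sum of the intersection
forms of these components, and in particular it is non-degenerate. By
Lemma~\ref{lem:cover}, each of the $2^{|V|-1}$ even chambers contributes one
connected double cover of $E$, with signature $0$. Each of the $2^{|V|-1}$ odd
chambers contributes two copies of $E$ with reversed orientation, with total
signature $-2$. Hence $\sign(K)=-2^{|V|}$.

The restriction $H^2(Y')\to H^2(P')$ is injective, it preserves the cup product
form, and its image is the annihilator of $K$. Poincar\'e duality in $P'$ identifies
this annihilator with $K^\perp$. Therefore
\[
\sign(Y')=\sign(K^\perp)=\sign(P')-\sign(K)=2^{|V|}\ .
\]
The same argument applies to $P\subset Y$. There the even and odd chambers
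contribute $+1$ and $-1$ respectively, so $\sign(Y)=\sign(P)=0$.
\end{proof}

These lemmas combine to give the Main Theorem.

\begin{proof}[Proof of the Main Theorem]
By Theorem~\ref{thm:trick} and Lemma~\ref{lem:hyperbolic}, $G$ is a torsion-free
hyperbolic group with the finite $4$-dimensional classifying space $Y$. The group
$W$ is countably infinite and $\sigma(w)$ is empty only for $w=1$, so
Lemmas~\ref{lem:sum} and~\ref{lem:summands} give the formula for $H^*(G,RG)$. If
$p$ divides $m$ then $\lambda=1$ in $\F_p[t,t^{-1}]$, and $G$ is a $4$-dimensional
Poincar\'e duality group over $\F_p$.

On the other hand $\lambda$ is not a unit in $\Q[t,t^{-1}]$. So if $H$ has finite
index in $G$, then $H^i(H,\Q H)$ is non-zero for both $i=3$ and $i=4$. Statement (1)
now follows from Lemma~\ref{lem:anr}. Statement (2) is Lemma~\ref{lem:signature},
the subgroup being $G'=\pi_1(Y')$.

For (3), suppose that $G$ acts freely, simplicially and cocompactly on an
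orientable, $\F_p$-acyclic, polyhedral $\F_p$-homology $n$-manifold $N$. Here
orientable means that the $n$-simplices can be oriented coherently. A finite complex
with the $\F_p$-homology of a sphere has the rational homology of the same sphere.
Applying this to links shows that $N$ is a $\Q$-homology $n$-manifold.

Let $H$ be a subgroup of finite index in $G$. Since $N$ is $\F_p$-acyclic, the
classifying map $N/H\to\U/H$ is an isomorphism on $\F_p$-homology. Both spaces are
finite complexes, so it is also an isomorphism on rational homology and cohomology.
Taking $H$ to be the orientation preserving subgroup gives $H_n(\U/H;\Q)\ne0$, and
so $n\le4$. Taking $H=G$ gives $H_4(N/G;\Q)\ne0$. Hence $n=4$ and $N/G$ is
orientable. It follows that
\[
\sign(N/G)=\pm\sign(Y)=0\qquad\text{and}\qquad
\sign(N/G')=\pm\sign(Y')\neq0\ .
\]
This contradicts Lemma~\ref{lem:mult}.
\end{proof}

The formula in the Main Theorem determines all the rings over which $G_m$ satisfies
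duality. In particular, duality over $\F_p$ does not imply duality over $\Q$ for
hyperbolic groups, and the set of primes at which duality holds can be any
non-empty finite set.

\begin{cor}\label{cor:rings}
The group $G_m$ is a Poincar\'e duality group over a non-zero commutative ring $R$
if and only if $m$ is nilpotent in $R$.
\end{cor}

\begin{proof}
By the Main Theorem, duality holds exactly when $\lambda$ is a unit in
$R[t,t^{-1}]$. If $m$ is nilpotent, then $\lambda$ is $1$ plus a nilpotent element.
If not, choose a prime ideal of $R$ that does not contain $m$. Over the quotient
domain $\lambda$ is not a monomial, so it is not a unit.
\end{proof}

We finish with the general form of the answer to Davis's question.

\begin{cor}
Let $R$ be a non-zero commutative ring of positive characteristic and let $n\ge4$.
There is an $n$-dimensional Poincar\'e duality group over $R$, with a finite
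classifying space, in which no subgroup of finite index is the fundamental group of
a closed aspherical $R$-homology manifold.
\end{cor}

\begin{proof}
Let $m$ be the characteristic of $R$ and let $H=G_m\times\Z^{n-4}$. This group acts
freely and cocompactly on $\U\times\R^{n-4}$, so its cohomology with group ring
coefficients is that of $G_m$ shifted up by $n-4$. By Corollary~\ref{cor:rings}, $H$
is an $n$-dimensional Poincar\'e duality group over $R$. Its cohomology with $\Q H$
coefficients is non-zero in degrees $n-1$ and $n$, and the same is true for its
subgroups of finite index.

Let $k$ be the quotient of $R$ by a maximal ideal, and let $p$ be the characteristic
of $k$. If $M$ is an $R$-homology $d$-manifold, then each complex $C_*(M,M-x;R)$ is
chain homotopy equivalent to a single copy of $R$ in degree $d$. Tensoring with $k$
shows that $M$ is a $k$-homology manifold, and hence an $\F_p$-homology manifold.
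The result follows from Lemma~\ref{lem:anr}.
\end{proof}

\end{document}
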